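\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Prob{\mathbb P}
\def\E{\mathbb E}
\def\one{\mathbf 1}
\def\eps{\varepsilon}
\def\cE{\mathcal E}
\def\cF{\mathcal F}
\def\cR{\mathcal R}
\def\cT{\mathcal T}
\def\sC{\mathsf C}
\def\sV{\mathsf V}
\def\sI{\mathsf I}
\DeclareMathOperator{\LE}{\mathsf{LE}}
\DeclareMathOperator{\Tr}{\mathsf{Trunk}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{The scaling limit of uniform spanning trees on the Sierpi\'nski carpet}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the uniform spanning tree of the Sierpi\'nski carpet graphs, equipped with its intrinsic metric, its uniform measure and its embedding in the plane, converges along the full sequence to a compact random $\R$-tree. The expected length $L_n$ of loop-erased random walk between two corners satisfies $L_{n+1}/L_n\to\lambda$ for some $\lambda\in(3,8)$. In its natural parametrization, the walk converges to a self-avoiding curve of Hausdorff dimension $\log\lambda/\log3$, and the limit tree has dimension $\log8/\log\lambda$. Since the carpet is infinitely ramified, no finite recursion is available. We use instead a local surgery based on the Aldous--Broder algorithm, which shows that the length of a branch is asymptotically determined by its shape.
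\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The Sierpi\'nski carpet $K$ is the basic example of a fractal that cannot be taken apart by removing finitely many points. Its $n$-th approximating graph $G_n$ has a vertex for each of the $8^n$ squares left after $n$ steps of the construction, and an edge for each pair of squares with a common side. Random walk and Brownian motion on the carpet have a well-developed theory \cite{BB89,KZ,BB99,BBKT}. This paper is about the \emph{uniform spanning tree} $T_n$ of $G_n$, whose branches are loop-erased random walks. Its natural unit of length is
\[ L_n=\E\bigl(\text{distance in $T_n$ between the two lower corners of $G_n$}\bigr). \]

For the Sierpi\'nski gasket, Shinoda, Teufl and Wagner \cite{STW} obtained a very complete picture. The corresponding length grows like $(\frac43+\frac1{15}\sqrt{205})^n$, loop-erased random walk converges as a parametrized curve (see also Hattori and Mizuno \cite{HM}), and the tree metric converges to that of an $\R$-tree. Their proofs encode the tree by a Galton--Watson process with finitely many types. This is possible because a cell of the gasket communicates with the rest of the graph through three vertices, and they point out that new difficulties begin with four. In the carpet the number of boundary vertices of a cell is unbounded.

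On the lattices $\mathbb Z^2$ and $\mathbb Z^3$ the same questions were answered in stages. In the plane, the growth exponent is due to Kenyon \cite{Kenyon}, the limit curve to Lawler, Schramm and Werner \cite{LSW}, the natural parametrization to Lawler and Viklund \cite{LV}, and the metric limit of the tree to \cite{BCK17,HS}. The corresponding steps in three dimensions are \cite{Shiraishi,Kozma,LS,ACHS}; see also \cite{CLS}. For the carpet, the closest earlier work is that of Cao \cite{Cao}. He proved that the range of loop-erased random walk converges in the Hausdorff metric to a simple path, and he explicitly left the time parametrization and the growth exponent for further study. We settle these two problems and obtain the limit of the whole tree. The main results are as follows.

\begin{itemize}
\item The limit $\lambda=\lim L_{n+1}/L_n$ exists, and $3<\lambda<8$. Distances in $T_n$, divided by $L_n$, converge jointly in law, and the limiting length of a branch is a measurable function of its range (Theorem~\ref{thm:length}).
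\item With its rescaled graph metric, uniform measure and embedding, $T_n$ converges in law in the spatial Gromov--Hausdorff--Prokhorov topology. The limit is a compact $\R$-tree of Hausdorff dimension $\log8/\log\lambda$ (Theorem~\ref{thm:tree}).
\item Loop-erased random walk between any two points, run at $L_n$ steps per unit time, converges in law in the uniform topology. The limit is self-avoiding and has Hausdorff dimension $\log\lambda/\log3>1$ (Theorem~\ref{thm:walk}).
\item Random walk on $T_n$ has a scaling limit, with time scale $8^nL_n$ (Corollary~\ref{cor:rw}).
\end{itemize}
All these limits hold along the full sequence. We do not find the value of $\lambda$, and we do not prove that $\lambda^{-n}L_n$ converges.

Two facts take the place of the mean matrix of \cite{STW}. First, boundary conditions increase the probability of a local event by at most a bounded factor (Proposition~\ref{prop:compare}). Secondly, any piece of a branch with well-separated ends can be inserted into any other branch at bounded cost (Proposition~\ref{prop:insert}). The second fact plays the role of primitivity of the matrix, and it is the main new ingredient. We deduce that the length of a branch is, up to a small error, a deterministic multiple of a weighted count of the cells it visits. This count is a continuous function of the range.

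Several ideas come from elsewhere. Approximation of a microscopic count by a mesoscopic one was used by Garban, Pete and Schramm \cite{GPS} and by Li and Shiraishi \cite{LS}. The insertion is in the spirit of Kesten's pattern theorem \cite{Kesten}, and the successive narrowing of two comparison constants resembles the uniqueness proof of Gwynne and Miller \cite{GM}. Section~\ref{sec:coarse}, on the shapes of branches, adapts arguments of \cite{ABNW,Schramm,Cao}.

\section{Notation and Preliminaries}

The letters $c,C$ denote positive constants that may change from line to line. They never depend on the size of a graph or cell, or on boundary conditions. We write $a\asymp b$ if $cb\le a\le Cb$. Distances $|x-y|$ and diameters in the plane refer to the maximum norm, and $B(x,r)$ is the set of vertices within distance $r$ of $x$. Paths and trees are often identified with their vertex sets, and $|S|$ is the cardinality of $S$. A maximum over the empty set is $0$.

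Let $H$ be a finite connected multigraph and $T$ its uniform spanning tree. We write $[x,y]$ for the path from $x$ to $y$ in $T$, and $T(F)$ for the smallest subtree containing a set $F$. Chronological loop erasure is denoted by $\LE$. By \emph{Wilson's algorithm} \cite{Wilson}, given $T(F)$, the path from $x$ to $T(F)$ is distributed as the loop erasure of simple random walk from $x$ stopped on hitting $T(F)$.

A \emph{minor} of a graph is a connected multigraph obtained by deleting and contracting edges; self-loops are discarded. It is \emph{intact} on a vertex set $U$ if no edge with an end in $U$ was deleted or contracted. Given the states of all edges with no end in $U$, the rest of $T$ is the uniform spanning tree of a minor that is intact on $U$.

The \emph{loop measure} gives a rooted closed walk of length $l\ge1$ mass $1/l$ times its random walk probability; see \cite[Chapter~9]{LL}. If $\mathfrak m$ is the mass of the loops that avoid a vertex $o$, the number of spanning trees is
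\begin{equation}\label{eq:matrixtree}
\tau(H)=e^{-\mathfrak m}\prod_{v\ne o}\deg v .
\end{equation}
The loops that visit $x$ and avoid a non-empty set $D\not\ni x$ have mass $\log g_D(x)$, where $g_D(x)$ is the expected number of visits to $x$ before hitting $D$, starting from $x$. If $p$ is the probability that this walk hits a set $W\not\ni x$ before $D$, then $g_D(x)\le g_{D\cup W}(x)+pg_D(x)$. Hence
\begin{equation}\label{eq:loops}
\text{the loops that visit $x$ and $W$ but avoid $D$ have mass at most $-\log(1-p)$.}
\end{equation}

Let $X$ be simple random walk from $x$ stopped on hitting a set $A$, and let $V\supseteq A\cup\{x\}$. Write $X^V$ for the sequence of visits of $X$ to $V$. Erasing chronologically only the loops based in $V$ gives the \emph{partial loop erasure} $\LE_V(X)$. It consists of the entries of $\LE(X^V)$, joined by excursions of $X$ away from $V$. Cao \cite[Theorem~1.1]{Cao} proved that
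\begin{equation}\label{eq:cao}
\LE(\LE_V(X))\text{ has the same law as }\LE(X).
\end{equation}

Finally, let $\omega$ be a walk from $a$ stopped on first hitting $b$. Orient $T$ towards $b$ and delete the outgoing edges of the vertices of $\omega$. Then add the edge by which $\omega$ first enters each of its vertices other than $a$. We call the resulting tree $T*\omega$ the \emph{sweep} of $T$ along $\omega$.

\begin{lemma}\label{lem:sweep}
If $a,b$ are fixed and $\omega$ is a simple random walk independent of $T$, then $T*\omega$ is a uniform spanning tree. For every $\omega$, the vertices of $\omega$ span a subtree of $T*\omega$, and edges of $T$ with no end on $\omega$ are kept. If a subtree $\Sigma$ of $T*\omega$ contains the vertices of $\omega$, then the path from any vertex $z$ to $\Sigma$ in $T*\omega$ is an initial part of the path from $z$ to $b$ in $T$.
\end{lemma}

\begin{proof}
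By the Aldous--Broder theorem \cite{Aldous,Broder}, we may realize $T$ as the set of first-entrance edges of an independent random walk from $b$. Then $T*\omega$ is the set of first-entrance edges of $\omega$ followed by that walk, and this concatenation is a random walk from $a$. The other assertions hold because vertices off $\omega$ keep their outgoing edges.
\end{proof}

\section{Construction of carpet graphs}

The vertices of $G_n$ are the pairs $(a,b)\in\{0,\dots,3^n-1\}^2$ such that $a$ and $b$ do not both have the ternary digit $1$ in the same position. Edges join nearest neighbours of $\mathbb Z^2$. The sets $V_n=3^{-n}VG_n$ increase, and the carpet $K$ is the closure of their union. For $x\in K$, let $x_n$ be a vertex of $G_n$ nearest to $3^nx$. For $F\subseteq K$ put $F_n=\{x_n:x\in F\}$.

An \emph{$h$-cell}, or cell of \emph{order} $h$, is a set $Q=3^hv+VG_h$ with $v\in VG_{n-h}$. Its \emph{square} is $3^hv+[0,3^h]^2$, and its \emph{mark} is the vertex $3^hv$. Two $h$-cells are adjacent if their squares share a side. Let $Q^i$ be the union of the $h$-cells in the $(2i+1)\times(2i+1)$ block of squares centred at $Q$, and put
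\[ Q^*=Q^{20}. \]
The block with $i=21$ is the \emph{window} of $Q$. The set of positions in it that are occupied by cells is the \emph{pattern} of $Q$. We call $Q$ \emph{ordinary} if $Q^{21}$ contains none of the four corner vertices of $G_n$. Subcells of ordinary cells are ordinary, and at most $C$ cells of each order are not ordinary.

\begin{lemma}\label{lem:geometry}
Let $Q$ be an $h$-cell.
\begin{enumerate}
\item The set $Q^1$ is connected.
\item If the window of $Q$ lies in the square of a cell $P$, then $P\setminus Q^i$ is connected for $i\le20$.
\item If a union of $h$-cells is connected and $h'<h$, then the adjacency graph of its $h'$-cells is $2$-connected.
\item There is an absolute constant $s$ such that, if $Q$ is ordinary, the square of every $(h+s-2)$-cell contains the window of an $h$-cell with the same pattern as $Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
The holes of the carpet are squares with disjoint closures. So a cell that touches $Q$ diagonally has a common neighbour with $Q$, which gives (1).

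For (2), consider an $h$-cell of $P$ lying, say, to the right of $Q^i$. Move to the right, and whenever a hole is in the way, move up along its side until it has been passed. This leads to the outer ring of $h$-cells of $P$ without meeting $Q^i$. That ring is connected and disjoint from $Q^i$.

The eight children of a cell form a cycle, and the cycles of adjacent cells are joined by three disjoint edges. This gives (3) by induction.

The window of an ordinary cell extends beyond at most one side of the square of $G_n$. Place $G_n$ in $G_{n+1}$ with that side along the central hole. The pattern is unchanged, and the window now lies inside the square of $G_{n+1}$. The pattern then occurs inside all larger cells too. Since there are finitely many patterns, (4) follows.
\end{proof}

We fix $s$. For an $(h+s)$-cell $P$, let $P'$ be the $(h+s-2)$-subcell whose mark differs from that of $P$ by $3^{h+s-2}(2,2)$. Put $P^\circ=(P')^1$. This set lies at distance at least $3^{h+s}/9$ from the border rows and columns of $P$. An $h$-cell is \emph{central} in $P$ if its window lies in the square of $P'$. Thus the pattern of every ordinary cell is that of a central cell.

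Let $\cR_n$ be effective resistance in $G_n$, and let $\mathcal D(f)$ be the sum of the squared differences of $f$ over edges. On $G_\infty=\bigcup_nG_n$ there is $\theta>0$ with
\begin{equation}\label{eq:resinf}
\cR_\infty(x,y)\asymp|x-y|^\theta ;
\end{equation}
see \cite{BB99,BCK05} and the account in \cite[Section~5.4]{Croydon15}. We need the following standard consequences.

\begin{lemma}\label{lem:walk}
The following hold for simple random walk on $G_n$.
\begin{enumerate}
\item $\cR_n(x,y)\asymp|x-y|^\theta$.
\item The walk from $y$ leaves $B(x,r)$ before hitting $x$ with probability at most $C(|x-y|/r)^{\theta/2}$.
\item If every vertex of $B(y,r)$ is within distance $t$ of $A$, then the walk from $y$ leaves $B(y,r)$ before hitting $A$ with probability at most $Ce^{-cr/t}$.
\item If $x,y$ lie in a connected set $\pi$ of diameter at most $Mr$, then the walk from $y$ hits $x$ before leaving the $r$-neighbourhood of $\pi$ with probability at least $c_M$.
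\end{enumerate}
\end{lemma}

\begin{proof}
We use the inequality $|f(x)-f(y)|^2\le\cR(x,y)\mathcal D(f)$. Let $r\ge1$. Cover the vertices of $G_\infty$ at distance in $(r,2r]$ from $x$ by boundedly many balls $B(z_i,cr)$ centred among them. The voltage $u_i$ with $u_i(x)=1$ and $u_i(z_i)=0$ has energy at most $Cr^{-\theta}$, so $u_i\le\frac12$ on $B(z_i,cr)$ if $c$ is small. Let $\chi$ equal $\min_i(2u_i-1)^+$ on $B(x,r)$ and $0$ elsewhere. Then $\chi(x)=1$ and $\mathcal D(\chi)\le Cr^{-\theta}$.

The lower bound in (1) follows from \eqref{eq:resinf} by Rayleigh monotonicity. For the upper bound, extend the voltage $f$ on $G_n$ with $f(x)=1$, $f(y)=0$ to $G_\infty$ by reflections, and take $r=3^n$. Testing \eqref{eq:resinf} with $\min(f,\chi)$ gives $c|x-y|^{-\theta}\le C/\cR_n(x,y)+C3^{-n\theta}$. This settles the case $|x-y|\le c3^n$, and the triangle inequality settles the rest.

As a function of $y$, the probability in (2) vanishes at $x$ and has energy at most $\mathcal D(\chi)$. This proves (2), and (3) follows by iteration. For (4), join $y$ to $x$ by a bounded chain of points of $\pi$ whose spacing is a small multiple of $r$, and apply (2) to each step. If $r$ is too small for this, then $\pi$ has boundedly many vertices and the claim is clear.
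\end{proof}

These estimates also apply in a minor, as long as the walk stays where the minor is intact. The next proposition is a consequence of the uniqueness of Brownian motion on $K$. Related statements appear in \cite{Cao,CaoChen}; we give a proof for our graphs.

\begin{proposition}\label{prop:res}
There are $r_n\asymp3^{n\theta}$ such that $\cR_n(x_n,y_n)/r_n$ converges for all $x,y\in K$.
\end{proposition}

\begin{proof}
For each of the $8^k$ pieces $S$ of $K$ of side $3^{-k}$, let $\psi_S\colon K\to S$ be the folding map, obtained by reflecting in the lines of the grid $3^{-k}\mathbb Z^2$. For a Dirichlet form $\cE$ on $L^2(K)$, with the uniform self-similar measure, put $\cE^S(g)=8^{-k}\cE(g\circ\psi_S)$. Barlow, Bass, Kumagai and Teplyaev \cite[Theorem~1.2]{BBKT} proved that, up to a factor, there is at most one non-zero, local, regular, conservative $\cE$ with the following two properties for all $k$. The forms $\cE^S$ are carried into one another by all isometries between pieces, and $\cE(f)=\sum_S\cE^S(f|_S)$ on the domain of $\cE$.

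Regard functions on $G_n$ as step functions on $K$. Let $\cE_n=3^{n\theta}\mathcal D$ on these functions and $\cE_n=\infty$ otherwise. Every subsequence has a further subsequence along which $\cE_n$ $\Gamma$-converges in $L^2(K)$ to a closed Markovian quadratic form $\cE$. By Lemma~\ref{lem:walk}(1), convergent sequences of bounded energy converge uniformly, with continuous limits. Hence, along the subsequence,
\[ 3^{-n\theta}\cR_n(x_n,y_n)\to\sup_f|f(x)-f(y)|^2/\cE(f)\asymp|x-y|^\theta . \]
So $\cE$ is non-zero, and its domain is an algebra of continuous functions that separates points. Thus $\cE$ is regular, and it is clearly conservative. We check the remaining hypotheses of the uniqueness theorem. All subsequential limits are then proportional, and we may take for $r_n$ the resistance between the two lower corners.

A \emph{recovery sequence} is a sequence $f_n\to f$ with $\cE_n(f_n)\to\cE(f)<\infty$. Sums of recovery sequences are recovery sequences, by the parallelogram law. Replacing $f_n$ by $\operatorname{sgn}(f_n)(|f_n|-\eps_n)^+$ with suitable $\eps_n\to0$, we may assume that $f_n$ vanishes on all squares that meet $\{f=0\}$. This proves locality.

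Let $\cE_n^S$ be the part of $\cE_n$ coming from edges inside $S$. Then $\cE_n(g\circ\psi_S)=8^k\cE^S_n(g)$. It follows that $\cE_n^S$ $\Gamma$-converges to $\cE^S$. Indeed, the lower bound is immediate, and for the upper bound we restrict a recovery sequence for $g\circ\psi_S$ to the piece where it has least energy. This proves invariance under isometries, and also $\cE'(f):=\sum_S\cE^S(f|_S)\le\cE(f)$.

For the reverse inequality, call a continuous $f$ \emph{gluable} if the functions $f|_S$ have recovery sequences that agree across all edges between different pieces. Gluable functions form a vector space, and they satisfy $\cE(f)\le\cE'(f)$. Let $f$ be continuous with $\cE'(f)<\infty$. Composing $f$ with a $1$-Lipschitz function close to the identity does not increase $\cE'$. By lower semicontinuity of $\cE$, we may therefore assume that $f$ is constant near the corners of the pieces. A bump at such a corner, copied by reflection to the pieces around it, is gluable. Subtracting bumps and using a partition of unity, we reduce to the case where the support of $f$ meets at most one side of the pieces. If it meets no side shared by two pieces, $f$ is gluable. If it meets the side shared by $S$ and $S'$, then $f$ is the sum of the even extension of $f|_S$ to $S\cup S'$ and a function on $S'$ that vanishes on all sides. Both are gluable.
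\end{proof}

\section{Uniform spanning trees}

\subsection{Shapes of branches}\label{sec:coarse}
Let $\Tr(r)$ be the set of vertices $z$ that lie on a tree path whose two ends are at distance at least $r$ from $z$. Whether $z\in\Tr(r)$ is determined by the edges in $B(z,r+1)$, so the definition makes sense in minors that are intact on this ball.

\begin{lemma}\label{lem:attach}
Let $t,M\ge1$, and let $H$ be a minor of $G_n$ that is intact on the $2Mt$-neighbourhood of a set $U$. Suppose that every vertex in the $Mt$-neighbourhood of $U$ is within distance $t$ of $F$. Given $T(F)$, with probability at least $1-C(1+t^{-1}\diam U)^2e^{-cM}$, the path from every $z\in U$ to $T(F)$ lies in $B(z,Mt)$.
\end{lemma}

\begin{proof}
Put $\rho_i=2^{-i/2}Mt/10$, and let $U_i$ be the neighbourhood of $U$ of radius $\sum_{l\ge i}\rho_l$. Let $F^{(0)}=F$, and obtain $F^{(i)}$ from $F^{(i-1)}$ by adding a maximal $2^{-i}t$-separated subset of $U_i$. At most $C4^i(M+t^{-1}\diam U)^2$ points $z$ are added at step $i+1$. By Wilson's algorithm and Lemma~\ref{lem:walk}(3), the path from such a $z$ to $T(F^{(i)})$ leaves $B(z,\rho_i)$ with probability at most $C\exp(-cM2^{i/2})$. Sum over $z$ and $i$. Since $U\subseteq F^{(i)}$ for large $i$ and $2\sum_i\rho_i\le Mt$, the lemma follows.
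\end{proof}

A subtree of $G_n$, or a sequence of distinct vertices, has an \emph{$(\eps,\delta)$-quasi-loop} if two of its vertices at distance at most $\delta3^n$ are joined in it by a path of diameter greater than $\eps3^n$. The next proof follows Schramm \cite{Schramm}.

\begin{lemma}\label{lem:quasi}
For $\eps>0$ there is $\delta>0$ such that the following holds for all large $n$, uniformly in $x,A,V$ as in \eqref{eq:cao}. The sequence $\LE(X^V)$ has an $(\eps,\delta)$-quasi-loop with probability at most $\eps$.
\end{lemma}

\begin{proof}
Measure distances in units of $3^n$. Let $\sigma_0=0$, and let $\sigma_{i+1}$ be the first time after $\sigma_i$ at which $X$ is at distance at least $\eps/10$ from $X(\sigma_i)$. Lemma~\ref{lem:walk}(2), applied along a bounded chain of points, shows that from any vertex the walk hits $A$ within $C_\eps$ such periods with probability at least $c_\eps$. So there is $M$ such that there are at most $M$ periods, except with probability $\eps/3$. There is also $\delta'>0$ such that, except with probability $\eps/3$, the walk moves by less than $\eps/30$ after first coming within $\delta'$ of $A$.

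Build the loop erasure as time goes on. Say that one of its vertices was \emph{born} when it was last appended to it. For $l<i$, let $S_{l,i}$ be the set of vertices present at time $\sigma_i$ and born by time $\sigma_l$.

Suppose that the final erasure has a quasi-loop from $z$ to $z'$, and let $\delta<\eps/20$. Some vertex $w$ between them is at distance greater than $0.45\eps$ from both. Each period has diameter at most $0.21\eps$. So there are $l<i$ such that $z$ is born by time $\sigma_l$, the vertex $w$ is born in $[\sigma_{l+1},\sigma_i]$, and $z'$ is born after $\sigma_i$. After $\sigma_i$ the walk therefore comes within $\delta$ of $S_{l,i}$. It never hits this set, since that would erase $w$. Outside the exceptional events above, $i\le M$ and $\dist(S_{l,i},A)>\delta'$. Apply Lemma~\ref{lem:walk}(2) at the first time after $\sigma_i$ when the walk is within $\delta$ of $S_{l,i}$. The total probability is at most $2\eps/3+CM^2(\delta/\delta')^{\theta/2}$.
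\end{proof}

\begin{lemma}\label{lem:coarse}
Let $\eps>0$.
\begin{enumerate}
\item For finite $F\subset K$ there is $\delta>0$ such that, for large $n$, the tree $T_n(F_n)$ has no $(\eps,\delta)$-quasi-loop with probability at least $1-\eps$.
\item There is $k$ such that, for large $n$, the following holds with probability at least $1-\eps$. We have $\Tr(\eps3^n)\subseteq T_n(3^nV_k)$, and every vertex is joined to a vertex of $3^nV_k$ by a tree path of diameter at most $\eps3^n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Any two vertices of $T_n(F_n)$ lie on a path between two points of $F_n$. So (1) follows from Lemma~\ref{lem:quasi} with $V=VG_n$.

For (2), again use units of $3^n$. By Lemma~\ref{lem:attach}, if $l$ is large, then with high probability all paths from vertices to $S=T_n(3^nV_l)$ have diameter at most $\eps/4$. This implies the inclusion, because one of the two halves of a path through a vertex outside $S$ leads away from $S$. Choose $\delta<\eps/4$ so that $S$ is unlikely to have an $(\eps/4,\delta)$-quasi-loop. Given $S$, choose a $\delta/2$-dense set of at most $C\delta^{-2}$ vertices $z\in S$. The mark of the $(n-k)$-cell of $z$ is joined to $S$ within distance $\delta/2$ of $z$, except with probability $C(3^{-k}/\delta)^{\theta/2}$. Take $k\ge l$ large and concatenate the three paths.
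\end{proof}

\begin{proposition}\label{prop:shape}
For finite $F\subset K$, the sets $3^{-n}[x_n,y_n]$, $x,y\in F$, converge jointly in law in the Hausdorff metric. We denote the limits by $\gamma_{xy}$.
\end{proposition}

\begin{proof}
All sets are rescaled by $3^{-n}$. We first show that the loop erasure of the walk $X$ from $x_n$ to a set $A_n$ converges in law whenever $A_n$ converges in the Hausdorff metric.

Suppose that $A_n=\{a_n:a\in A\}$ for a finite set $A$. Let $V$ consist of the vertices that approximate $V_k\cup A\cup\{x\}$. Up to repetitions, $X^V$ is the walk on the network induced on $V$. The Laplacian of this network, grounded at a vertex $a$, has inverse $\frac12(\cR_n(u,a)+\cR_n(v,a)-\cR_n(u,v))$. Its conductances are $O_V(1/r_n)$. By Proposition~\ref{prop:res}, the conductances multiplied by $r_n$ converge to those of a connected network. Hence $\LE(X^V)$ converges in law.

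Given $\eps$, choose $\delta$ as in Lemma~\ref{lem:quasi}. Divide time into periods as in its proof, now with step $\delta/10$. If $k$ is large, then with high probability every period contains a visit to $V$, so all excursions from $V$ have diameter at most $\delta/2$. If moreover $\LE(X^V)$ has no $(\eps,\delta)$-quasi-loop, every loop of $\LE_V(X)$ has diameter at most $\eps+\delta$. Then $\LE(\LE_V(X))$ is within $\eps+\delta$ of $\LE(X^V)$. By \eqref{eq:cao}, the laws of $\LE(X)$ form a Cauchy sequence.

For general $A_n$, approximate the limit by a finite set. After the walk hits one of the two targets, it is likely to hit the other before moving by $\delta$. In the absence of an $(\eps,\delta)$-quasi-loop, this last piece changes the loop erasure by at most $\eps+\delta$. This proves the first claim. Wilson's algorithm and induction on $|F|$ now show that the set $T_n(F_n)$ converges in law.

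For large $n,n'$ we can therefore couple the two spanned trees so that, with high probability, they are $\delta/3$-close and have no $(\eps,\delta)$-quasi-loops. Follow $[x_n,y_n]$, and choose a nearby vertex of the other tree at each step. Consecutive choices are joined by paths of diameter at most $\eps$. So $[x_{n'},y_{n'}]$ lies within $\eps+\delta$ of $[x_n,y_n]$, and conversely. The joint laws thus form a Cauchy sequence.
\end{proof}

\subsection{Boundary conditions}

\begin{proposition}\label{prop:compare}
Let $Q$ be an ordinary $h$-cell and $H$ a minor intact on $Q^*$. Let $Q_0$ be central in a cell $P$ and have the same pattern as $Q$, and let $H'$ be a minor intact on $P^\circ$. Identify $Q^*$ with $Q_0^*$ by translation. Then $\Prob_H(E)\le C\,\Prob_{H'}(E)$ for every event $E$ determined by the edges with both ends in $Q^3$.
\end{proposition}

\begin{proof}
Let $a$ be a configuration of these edges with $\Prob_H(a)>0$. Obtain $H_a$ and $H'_a$ by contracting its present edges and deleting its absent ones. Each cluster of $a$ has an edge leaving $Q^3$, so $H'_a$ is connected by Lemma~\ref{lem:geometry}(2). We have $\Prob_H(a)=\tau(H_a)/\tau(H)$, and likewise for $H'$.

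Put $r=3^h$ and $A=Q^5\setminus Q^4$, and fix $o\in A$. In each of the four graphs, call a loop \emph{long} if it avoids $o$ and visits both $Q^3$ and the complement of $Q^{19}$. Apply \eqref{eq:matrixtree}. In the ratio $\Prob_H(a)/\Prob_{H'}(a)$, the degrees cancel, and so do all loops that are not long. Writing $\mathfrak l$ for the mass of the long loops, we get
\[ \log\frac{\Prob_H(a)}{\Prob_{H'}(a)}=\mathfrak l(H)-\mathfrak l(H_a)-\mathfrak l(H')+\mathfrak l(H'_a)\le\mathfrak l(H)+\mathfrak l(H'_a). \]

Let $A_i$ be the $2^{-i/2}r$-neighbourhood of $A$, and $F_i$ a maximal $2^{-i}r$-separated subset of $A_i$. Then $|F_i|\le C4^i$, and $F_i=A$ for large $i$. Fix a large absolute constant $i_0$. A long loop visits $A$ and leaves $A_{i_0}$. If it avoids $F_{i_0}$, then for some $i\ge i_0$ it visits $F_{i+1}$, avoids $F_i$ and leaves $A_i$. By \eqref{eq:loops} and Lemma~\ref{lem:walk}(3), these loops have mass at most $C\sum_i4^i\exp(-c2^{i/2})\le C$.

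It remains to bound the mass of long loops through a fixed $x\in F_{i_0}$. In $H$, let $\hat Q$ be the $(h+2)$-cell containing $Q$. The set $\hat Q^1$ is connected and lies between $Q^6$ and $Q^{17}$. By Lemma~\ref{lem:walk}(4), the walk from $x$ hits $o$ before leaving $Q^{19}$ with probability at least $c$. In $H'_a$, the walk from $x$ hits $A$ before moving by $r/2$ with probability at least $\frac12$. With probability at least $c$ it then reaches $o$ within the $r/2$-neighbourhood of the connected set $P'\setminus Q^4$, and so before hitting $Q^3$. In both cases \eqref{eq:loops} gives a bounded mass.
\end{proof}

A \emph{setting} for an ordinary $h$-cell $Q$, or a setting of order $h$, consists of a minor $H$ intact on $Q^*$ and two vertices $\alpha,\beta$ of $H$ outside $Q^*$. We then write $\gamma=[\alpha,\beta]$. A setting for $Q$ is also a setting for each subcell. Let $\cF_Q$ be generated by the edges with no end in $Q^*$. Conditioning on $\cF_Q$ produces another setting for $Q$. Define
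\[ \sV_Q=\{\gamma\cap Q^*\ne\varnothing\},\qquad \sC_Q=\{\diam(\gamma\cap Q)\ge3^h/20\}. \]
The event $\sV_Q$ is in $\cF_Q$, since it says that the revealed edges do not join $\alpha$ to $\beta$. On $\sC_Q$ we say that $\gamma$ \emph{crosses} $Q$. For $h\ge3$, counting the values taken by one coordinate shows that
\begin{equation}\label{eq:cross}
\text{a path that meets $Q$ and leaves $Q^1$ crosses one of the $h$-cells of $Q^1$.}
\end{equation}

\begin{lemma}\label{lem:stable}
Consider a setting for $Q$ in which $H$ is intact on $Q^q$, where $q\ge22$. Let $\Gamma_Q$ be the vertex set of $T(Q^{21}\cup\{\alpha,\beta\})$. Then $\Gamma_Q$ is $\cF_Q$-measurable and contains $\gamma$. On $\sV_Q$,
\[ \Prob(\Gamma_Q\not\subseteq\gamma\cup Q^q\mid\gamma)\le\eps_q, \]
where $\eps_q$ depends only on $q$ and tends to $0$ as $q\to\infty$.
\end{lemma}

\begin{proof}
A vertex outside $Q^{21}$ lies in $\Gamma_Q$ exactly when it is on a tree path between two vertices of $Q^{21}\cup\{\alpha,\beta\}$ that has no interior vertex in $Q^{21}$. Such a path has no edge with an end in $Q^*$, which proves measurability. Let $F$ consist of $\alpha,\beta$ and the marks of the $h$-cells of $Q^{21+M}$, where $1\ll M\ll q$. Given $\gamma$, all these marks are joined to $\gamma$ inside $Q^q$, except with probability $CM^2(M/q)^{\theta/2}$. Now apply Lemma~\ref{lem:attach} with $U=Q^{21}$ and $t=3^h$, and let $M\to\infty$ slowly with $q$.
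\end{proof}

\subsection{Insertion of strands}
Let $Q$ be an $h$-cell and $r=3^h$. A \emph{strand} of $Q$ is a tree path contained in $\Tr(r)$ that meets $Q$, has both ends outside $Q^1$, and has all other vertices in $Q^1$. The strands are determined by the edges in $Q^3$. In any setting for $Q$ they cover $\gamma\cap Q$.

Given $\delta\le1/100$ and $k$, call a vertex $z\in\Tr(r/100)$ \emph{regular at scale $r$} if
\begin{itemize}
\item[(R1)] $[z,z']\subseteq B(z,r/100)$ for every $z'\in\Tr(r/100)\cap B(z,\delta r)$, and
\item[(R2)] $[z,\hat z]\subseteq B(z,\delta^2r)$ for the mark $\hat z$ of some $(h-k)$-cell.
\end{itemize}
For $h\ge5$ this depends only on the edges in $B(z,r/40)$. Let $p\in(0,1)$. Apply Lemma~\ref{lem:coarse} in $G_{h+s}$ and then Proposition~\ref{prop:compare}. We obtain $\delta$, which may be taken as small as we wish, and then $k$ and $h_p$ with the following property:
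\begin{equation}\label{eq:regular}
\Prob_H\bigl(\text{all vertices of }Q^2\cap\Tr(r/100)\text{ are regular at scale }r\bigr)\ge1-p
\end{equation}
whenever $h\ge h_p$, the $h$-cell $Q$ is ordinary and $H$ is intact on $Q^*$. For each $p$ we fix such parameters, with $\delta$ small enough and $h_p$ large enough for the proof below.

Let $\sI_Q$ be the event that every vertex of $\Tr(r/100)\setminus Q^1$ with a neighbour in $Q^1$ is regular at scale $r$. Let $g\ge0$ be a function on subsets of $VG_h$, transported to all $h$-cells by translation. Define
\[ \langle g\rangle_h=\max_{Q\text{ central in }G_{h+s}}\E_{G_{h+s}}\Bigl(\one_{\sI_Q}\max_{\eta\text{ a strand of }Q}g(\eta\cap Q)\Bigr). \]
This quantity depends on $p$. It is monotone and subadditive in $g$.

\begin{proposition}\label{prop:insert}
Let $h\ge h_p$. In every setting for an ordinary $(h+s)$-cell $P$, and for every $g\ge0$,
\[ \E\Bigl(\sum_{h\text{-cells }Q\subseteq P}g(\gamma\cap Q)\Bigm|\cF_P\Bigr)\ge c_p\,\langle g\rangle_h\bigl(\Prob(\sC_P\mid\cF_P)-p\one_{\sV_P}\bigr). \]
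\end{proposition}

\begin{proof}
The right side vanishes outside $\sV_P$, and conditioning produces another setting. So it suffices to prove
\begin{equation}\label{eq:goal}
\E g(\gamma\cap Q)\ge c_p\langle g\rangle_h(\Prob(\sC_P)-p),
\end{equation}
where $Q$ is the central cell of $P$ in the position that attains $\langle g\rangle_h$. Put $r=3^h$, $R=3^{h+s}$ and $\rho=\delta^2R$. Let $\ell$ be the power of $3$ with $\delta r/30<\ell\le\delta r/10$. Since $\delta$ is small and $h$ is large, $\rho/\ell$ is small and $\ell$ is large.

\emph{Step 1: the starting event.} Let $\mathsf O$ be the event that $\sC_P$ occurs and every vertex of $P\cap\Tr(R/100)$ with a neighbour outside $P$ is regular at scale $R$. It is determined by the edges with no end in $P^\circ$. Indeed, either these edges join $\alpha$ to $\beta$ and so determine $\gamma$, or $\gamma$ meets $P^\circ$ and so crosses $P$. Condition on these edges. By Proposition~\ref{prop:compare} and \eqref{eq:regular},
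\begin{equation}\label{eq:start}
\E\Bigl(\one_{\mathsf O\cap\sI_Q}\max_\eta g(\eta\cap Q)\Bigr)\ge c\,\langle g\rangle_h(\Prob(\sC_P)-p).
\end{equation}

\emph{Step 2: three corridors.} Fix a tree $T\in\mathsf O\cap\sI_Q$ in which $Q$ has a strand. Let $\eta$ be a strand that attains the maximum, with ends $u,v$. Let $u',v'$ be the first and last vertices of $\gamma$ in $P$. Square brackets will always refer to this tree $T$. The four vertices are regular, so there are marks $\hat u,\hat v,\hat u'$ joined to $u,v,u'$ within distance $\rho$.

Since $[u',v']$ has diameter at least $R/20$, (R1) shows that $[\alpha,u']$ avoids $B(v',\delta r)$ and $[\beta,v']$ avoids $B(u',\delta r)$. Likewise $\eta$, traversed from $u$ to $v$, visits $B(u,\delta r)$ only before its first visit to $Q$, and $B(v,\delta r)$ only after its last. In particular, $u,v,u',v'$ are at mutual distances greater than $\delta r$.

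Call cells of side $\ell$ \emph{small}. For a chain $W$ of adjacent small cells, let $\pi(W)$ consist of the two end cells, the ring of vertices around the central hole of each cell, and a straight path between each two consecutive rings that extends a side of these rings. This set is connected. Apart from the end cells, it lies at distance at least $\ell/3$ from all vertices outside the chain.

By Lemma~\ref{lem:geometry}(2),(3) and Menger's theorem, there are disjoint chains $W_1,W_2$ of small cells in $P\setminus Q^1$ that join $\{u',v'\}$ to $\{u,v\}$. Name the ends of $\eta$ so that $W_1$ joins $u'$ to $u$. Let $D_i$ be the $\ell/10$-neighbourhood of $\pi(W_i)$. Then $D_1\cap D_2=\varnothing$ and
\[ B(u,\rho)\cup B(u',\rho)\subseteq D_1\subseteq(P\setminus Q^1)\cup B(u,\delta r)\cup B(u',\delta r), \]
and similarly for $D_2$. Next, let $w$ be the first vertex of $[\hat u,\hat u']$ outside $Q^2$. Choose a chain $W_0$ of small cells in $P\setminus Q^2$ from $w$ to $u'$. Let $D_0$ be the $\rho$-neighbourhood of $\pi(W_0)\cup[u',\hat u']$. The preceding facts give:
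\begin{itemize}
\item[(a)] $[\alpha,u']\cup[u',\hat u']$ avoids $D_2$, and $[\beta,v']$ avoids $D_0\cup D_1$.
\item[(b)] The path $\zeta=[\hat u,\hat v]$ satisfies $\zeta\cap Q=\eta\cap Q$ and avoids $D_0$. It meets $D_1$ only before its first visit to $Q$, and $D_2$ only after its last.
\end{itemize}

\emph{Step 3: three sweeps.} Let $\omega_0,\omega_1,\omega_2$ be independent random walks. They start at the marks of the small cells of $w,u',v'$ and are stopped at $\hat u',\hat u,\hat v$, respectively. Let $u^-$ be the first vertex of $[\alpha,\hat u']$ on $\omega_0$. Consider the event
\begin{equation}\label{eq:walks}
\omega_i\subseteq D_i\quad(i=0,1,2),\qquad w\in\omega_0,\quad u^-\in\omega_1,\quad v'\in\omega_2 .
\end{equation}
If $\omega_0\subseteq D_0$, then $u^-$ lies in $[u',\hat u']$ or in $D_0\setminus P$, so it is within $2\rho$ of the small cell of $u'$. By Lemma~\ref{lem:walk}(2),(4), each walk has probability at least $c_p$ to visit the prescribed vertex while staying near its starting cell, and then to reach its target inside its corridor. So \eqref{eq:walks} has probability at least $c_p$. We follow the effect of the three sweeps on this event, using Lemma~\ref{lem:sweep}.

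In $T'=T*\omega_0$ the path $\zeta$ is kept. The path from $\hat u$ to $\omega_0$ is part of $[\hat u,w]$. Let $\Sigma$ be the subtree formed by this path and $\omega_0$. The path $[\alpha,u^-]$ meets $\Sigma$ only at $u^-$. The path $[\beta,\hat u']$ begins with $[\beta,v']$, which avoids $\Sigma$. Hence the paths in $T'$ from $\alpha$ and $\beta$ to $\hat u$ begin with $[\alpha,u^-]$ and $[\beta,v']$, respectively.

In $T''=T'*\omega_1$ the path from $\hat v$ to $\omega_1$ is a part of $\zeta$, and it contains $\zeta\cap Q$ by (b). Let $\Sigma$ now be formed by this path and $\omega_1$. The path in $T''$ from $\alpha$ to $\hat v$ consists of an initial part of $[\alpha,u^-]$, a path within $\omega_1$, and this part of $\zeta$. By (a), the path in $T''$ from $\beta$ to $\hat v$ begins with $[\beta,v']$, and $[\beta,v']$ is disjoint from the path from $\alpha$.

By (a) and (b), the path in $T''$ from $\alpha$ to $\hat v$ meets $\omega_2$ only after its last visit to $Q$. The path from $\beta$ meets $\omega_2$ at $v'$ at the latest. In $T'''=T''*\omega_2$, these two initial parts are kept and are joined within $\omega_2$. Thus the path from $\alpha$ to $\beta$ in $T'''$ meets $Q$ exactly in $\eta\cap Q$.

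The six endpoints of the walks depend on $T$, but they are marks from a deterministic set of size at most $C_p$. For each \emph{fixed} choice of six marks, three independent sweeps of a uniform tree give a uniform tree. Summing over the choices shows that $C_p\,\E g(\gamma\cap Q)$ is at least the left side of \eqref{eq:start}. This proves \eqref{eq:goal}.
\end{proof}

\section{Loop-erased random walk on carpet graphs}

After summation over cells, the error $p\one_{\sV_P}$ in Proposition~\ref{prop:insert} can be absorbed.

\begin{lemma}\label{lem:sum}
Let $p\le\frac12\,43^{-2}$ and $h\ge h_p$. Suppose that $(H,\alpha,\beta)$ is a setting for every member of a family $\mathcal P$ of ordinary $(h+s)$-cells. Let $b$ be the number of $P\in\mathcal P$ with $P^{21}\not\subseteq\bigcup\mathcal P$. Then, for $g\ge0$,
\[ \E\sum_{h\text{-cells }Q\subseteq\bigcup\mathcal P}g(\gamma\cap Q)\ge c_p\langle g\rangle_h\Bigl(\sum_{P\in\mathcal P}\Prob(\sV_P)-2b\Bigr). \]
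\end{lemma}

\begin{proof}
By \eqref{eq:cross}, $\sum_{\mathcal P}\one_{\sV_P}\le43^2\sum_{\mathcal P}\one_{\sC_P}+b$. Now sum the inequality of Proposition~\ref{prop:insert}.
\end{proof}

Let $\gamma_n$ be the path in $T_n$ between the two lower corners, and let $y(n,h)$ be the expected number of $h$-cells that it meets. Then $y(n,0)=L_n+1$ and $y(n,h)\ge3^{n-h}$, and changing $h$ by one changes $y(n,h)$ by a factor of at most $8$. For the family of all ordinary cells, $b\le C$. Hence
\begin{equation}\label{eq:global}
\E\sum_{h\text{-cells }Q}g(\gamma_n\cap Q)\ge c_p\,y(n,h)\langle g\rangle_h\qquad(h_p\le h\le n-C).
\end{equation}
The lower bound in the next lemma comes from detours at all scales, as in \cite{AB}.

\begin{lemma}\label{lem:growth}
There are $3<\Lambda\le\Lambda'<8$ such that $c\Lambda^{n-h}\le y(n,h)\le C(\Lambda')^{n-h}$ for $0\le h\le n$.
\end{lemma}

\begin{proof}
Take an ordinary $h$-cell $Q$ on the bottom side of a large carpet graph. Put $r=3^h$, with $h\ge5$, and use coordinates relative to the mark of $Q$. Consider the path that starts at $(-5r,r/3-1)$, runs to the right under the central hole of $Q$, goes up the right side of the hole, and returns to $(-5r,2r/3)$. By Lemma~\ref{lem:walk}(4), with probability at least $c$ the tree path between its ends stays within $r/100$ of it. In that case $Q$ has a strand $\eta$ with the following properties:
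\begin{equation}\label{eq:turn}
\parbox{0.85\textwidth}{$\eta$ meets every column of the $(h-1)$-cell below the hole and every column of the one above it, misses the lower left $(h-2)$-cell of $Q$, and contains a vertex of $Q$ at distance at least $r/4$ from the boundary of its square.}
\end{equation}
By Proposition~\ref{prop:compare}, some central cell of $G_{h+s}$ has such a strand with probability at least an absolute constant $c_0$. From now on we only consider $p\le\min(c_0/2,\frac12\,43^{-2})$. Then \eqref{eq:turn} and $\sI_Q$ hold together with probability at least $c_0/2$. Fix one such $p$ for this proof.

Let $w_h(S)$ be the sum over $h$-cells $Q$ of the number of columns met by $S\cap Q$. It decreases with $h$, and $3^n\le\E w_h(\gamma_n)\le3^hy(n,h)$. By \eqref{eq:turn}, $\langle w_{h-1}-w_h\rangle_h\ge c3^h$. So \eqref{eq:global} gives
\[ \E w_{h-1}(\gamma_n)\ge(1+c)\,\E w_h(\gamma_n)\qquad(h_p\le h\le n-C), \]
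and the lower bound follows by iteration. For the upper bound, let $g$ indicate that a subset of an $h$-cell is non-empty and misses an $(h-2)$-subcell. Then $\langle g\rangle_h\ge c$, so $y(n,h-2)\le(64-c)y(n,h)$ in the same range.
\end{proof}

We now introduce the cell counts. For a vertex $z$ of a $j$-cell $Q$, let $\chi_Q(z)\in[3^{-j},1]$ be $2\cdot3^{-j}$ times the distance from $z+(\frac12,\frac12)$ to the boundary of the square of $Q$. Put
\[ N_j(S)=\sum_{j\text{-cells }Q}\ \max_{z\in S\cap Q}\chi_Q(z). \]
Thus $N_0(S)=|S|$. Each $N_j$ is monotone and subadditive, and it is additive over disjoint cells of order at least $j$. For an $h$-cell $Q$ with $h\ge j$, define
\[ Z^j_Q=N_j\Bigl(Q\cap\bigcup\{\text{strands of }Q\}\Bigr),\qquad m^j_h=\sup\E_HZ^j_Q,\qquad m_h=m_h^0 . \]
The supremum is over all ordinary $h$-cells of all carpet graphs and all minors $H$ intact on $Q^*$. Within a subcell, the strands of $Q$ are covered by those of the subcell. So $Z^j_Q\le\sum Z^j_{Q'}$, the sum being over the subcells of any given order at least $j$. In particular, $m^j_j\le1$ and $m^j_{h+1}\le8m^j_h$. In any setting for $Q$,
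\begin{equation}\label{eq:upper}
\E(N_j(\gamma\cap Q)\mid\cF_Q)\le m_h^j\one_{\sV_Q}.
\end{equation}

Corners and endpoints are handled by the following \emph{Whitney decomposition}. Given a set $F$ of boundedly many vertices, call a cell $Q$ \emph{admissible} if it is ordinary and $Q^*\cap F=\varnothing$. At most $C$ cells of each order are not admissible. So the union of the non-admissible $h$-cells splits into at most $C$ admissible cells of each order in $[j,h)$, and at most $C$ further $j$-cells.

\begin{proposition}\label{prop:means}
Uniformly in $0\le j\le h\le n$, we have $m^j_j\asymp1$ and $m^j_n\asymp y(n,h)\,m^j_h$. Moreover, for every sufficiently small $p$,
\begin{equation}\label{eq:reference}
\langle N_j\rangle_h\ge c_p\,m_h^j\qquad(h\ge j+C_p).
\end{equation}
\end{proposition}

\begin{proof}
Put $M_h=1+\sum_{i=j}^hm_i^j$ and $j'=\max(j,h_p)$. By \eqref{eq:upper} and the Whitney decomposition,
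\begin{equation}\label{eq:upperglobal}
\E N_j(\gamma_n)\le C\bigl(y(n,h)m_h^j+M_h\bigr).
\end{equation}

Let $Q$ be central in $G_{h+s}$, with $h\ge j'+3$. On $\sI_Q$, a strand with ends $u,v$ has the same intersection with $Q$ as $[\hat u,\hat v]$. So there are at most $C_p$ different intersections, and $\E(Z_Q^j\one_{\sI_Q})\le C_p\langle N_j\rangle_h$. For every $(h-3)$-subcell $Q'$ of $Q$, the event $\sI_Q$ belongs to $\cF_{Q'}$. Hence $\E(Z^j_Q\one_{\sI_Q^c})\le8^3p\,m^j_{h-3}$. By Proposition~\ref{prop:compare},
\begin{equation}\label{eq:split}
m_h^j\le C_p\langle N_j\rangle_h+C_0\,p\,m^j_{h-3}\qquad(h\ge j'+3),
\end{equation}
where $C_0$ does not depend on $p$. Also $\langle N_j\rangle_{j'}\ge c_p$ by \eqref{eq:turn}. Here we use the last property in \eqref{eq:turn} if $j'=j$, and the bound $\chi_Q\ge3^{-j}$ if $j<h_p$.

First fix $p$ with $C_0p\le\frac12$. The terms $m^j_i$ with $i<j'+3$ are bounded, so summing \eqref{eq:split} gives $M_h\le C\sum_{i=j'}^h\langle N_j\rangle_i$ for $h\ge j'$. Apply \eqref{eq:global} and Lemma~\ref{lem:growth} to each term, and then \eqref{eq:upperglobal} with $h=n$. For $j'\le h\le n-C$ we get
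\[ M_h\le C\Lambda^{h-n}\,\E N_j(\gamma_n)\le C\Lambda^{h-n}M_n . \]
Since $M_h$ is increasing and $j'-j$ is bounded, there is a constant $J$ with $M_h\le\frac12M_{h+J}$ for all $h\ge j$. Therefore $M_h\le M_{h+J}-M_h\le Cm^j_h$. Thus $m_h^j\asymp M_h$, and in particular $m^j_j\asymp1$ and $m^j_{h+1}\asymp m_h^j$.

For every sufficiently small $p$, the last term of \eqref{eq:split} is now at most $\frac12m_h^j$. This proves \eqref{eq:reference}. Together with \eqref{eq:global} and \eqref{eq:upperglobal}, it gives $\E N_j(\gamma_n)\asymp y(n,h)m_h^j$ for $j+C\le h\le n-C$. Taking $h=n-C$ yields
\begin{equation}\label{eq:cornermean}
\E N_j(\gamma_n)\asymp m_n^j\qquad(n\ge j+C).
\end{equation}
This proves the remaining assertion for $j+C\le h\le n-C$. The other cases follow by shifting $h$ by a bounded amount, or are trivial because $n-j$ is bounded.
\end{proof}

We will use the proposition in the form
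\begin{equation}\label{eq:scales}
L_n\asymp m_n\quad(n\ge1),\qquad m_j\,m_h^j\asymp m_h,\qquad c\Lambda^Jm_h\le m_{h+J}\le8^Jm_h .
\end{equation}

\begin{lemma}\label{lem:moments}
For every integer $l\ge1$, we have $\E_H(Z_Q^j)^l\le C_l(m_h^j)^l$ whenever $Q$ is an ordinary $h$-cell, $h\ge j$, and $H$ is intact on $Q^*$.
\end{lemma}

\begin{proof}
Let $\mu_l(h)$ be the supremum of the left side. We use induction on $l$, the case $l=1$ being the definition. Split the $h$-subcells of an ordinary $(h+J)$-cell into $625$ classes according to their position modulo $25$. If $Q\ne Q'$ are in the same class, then $Z^j_{Q'}$ is $\cF_Q$-measurable. So mixed moments within a class are bounded by products of the $\mu_i(h)$. Expanding the $l$-th power gives
\[ \mu_l(h+J)\le625^l\,8^J\mu_l(h)+C_{l,J}(m_h^j)^l . \]
We have $m^j_{h+J}\ge c3^Jm^j_h$, and $3^l>8$ for $l\ge2$. For large $J$, the ratios $z_h=\mu_l(h)/(m_h^j)^l$ therefore satisfy $z_{h+J}\le\frac12z_h+C_{l,J}$. They are bounded for $j\le h<j+J$, and hence for all $h$.
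\end{proof}

\section{Convergence of the length}

Fix $p$ small enough for \eqref{eq:reference}. We compare $N_0$ with $\widetilde N=m_jN_j$, uniformly in $j$. Throughout this section $h\ge j+k_0$, where $k_0$ is a sufficiently large constant.

Consider a setting for an $(h+J)$-cell $P$, and put $y=\sum_Q\Prob(\sV_Q)$, the sum being over the $h$-subcells of $P$. Lemma~\ref{lem:sum} applies to this family with $b\le C3^J$. Together with \eqref{eq:upper}, \eqref{eq:reference} and \eqref{eq:scales}, it gives
\begin{equation}\label{eq:twosided}
c\,m_h(y-C3^J)\le\E N(\gamma\cap P)\le C\,m_hy\qquad\text{for }N=N_0\text{ and }N=\widetilde N .
\end{equation}
Since $\E N_0(\gamma\cap P)\le m_{h+J}$, it follows that
\begin{equation}\label{eq:ybound}
m_hy\le Cm_{h+J}.
\end{equation}
For a linear combination $f$ of $N_0$ and $\widetilde N$, define its \emph{deficit}
\[ \Delta_h(f)=m_h^{-1}\sup\E\bigl(f(\gamma\cap Q)^-\bigr), \]
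where $t^-=\max(-t,0)$ and the supremum is over all settings of order $h$. By additivity, conditioning and \eqref{eq:ybound},
\begin{equation}\label{eq:persist}
\Delta_{h'}(f)\le C\Delta_h(f)\qquad(h'\ge h).
\end{equation}

The next lemma is a one-sided law of large numbers. Its proof uses a test function and local dependence, as in Stein's method.

\begin{lemma}\label{lem:lln}
Fix a bound on the two coefficients of $f$. For $\eps\in(0,1)$ there is $J=J(\eps)$ with the following property. If $\E f(\gamma\cap Q)\ge-\eps m_h$ in all settings of order $h$, then $\Delta_{h+J}(f)\le C\eps$.
\end{lemma}

\begin{proof}
Take a setting for an $(h+J)$-cell $P$. For its $h$-subcells put $W_Q=f(\gamma\cap Q)$, and let $S=\sum_QW_Q$. By assumption and Lemma~\ref{lem:moments},
\[ \E(W_Q\mid\cF_Q)\ge-\eps m_h\one_{\sV_Q},\qquad\E(W_Q^2\mid\cF_Q)\le Cm_h^2\one_{\sV_Q}. \]
Choose $q$ in Lemma~\ref{lem:stable} with $\eps_q\le\eps^2$, and let $3^J\ge q$. The variable $S_Q=f((\Gamma_Q\cap P)\setminus Q^q)$ is $\cF_Q$-measurable. Put $\psi(t)=\min(1,t^-/(\eps m_{h+J}))$, so that $t^-\le\eps m_{h+J}-t\psi(t)$. Then
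\[ \E S^-\le\eps m_{h+J}-\sum_Q\E\bigl(W_Q\psi(S_Q)\bigr)+\sum_Q\E\bigl(|W_Q|\,|\psi(S)-\psi(S_Q)|\bigr). \]
By conditioning and \eqref{eq:ybound}, the second term, with its sign, is at most $\eps m_hy\le C\eps m_{h+J}$. In the last sum, the events $\{|W_Q|>m_h/\eps\}$ contribute at most $C\eps m_hy$. When $\Gamma_Q\subseteq\gamma\cup Q^q$, the difference $S-S_Q$ is the sum of $W_{Q'}$ over the $h$-cells $Q'\subseteq P\cap Q^q$. So the rest of the last sum is at most
\[ \frac{m_h}{\eps}\Bigl(\eps_q\,y+\frac{(2q+1)^2}{\eps m_{h+J}}\sum_{Q'}\E|W_{Q'}|\Bigr)\le C\eps m_{h+J}+Cq^2\eps^{-2}m_h . \]
For large $J$ the last term is at most $\eps m_{h+J}$, by \eqref{eq:scales}.
\end{proof}

\begin{proposition}\label{prop:ratio}
For every $\eps>0$ there are an integer $k$ and numbers $a_j\ge0$, $j\ge0$, such that
\[ \E\bigl|N_0([\alpha,\beta])-a_jN_j([\alpha,\beta])\bigr|\le\eps L_n \]
for all $n\ge j+k$ and all vertices $\alpha,\beta$ of $G_n$.
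\end{proposition}

\begin{proof}
By \eqref{eq:twosided} there is a constant $C_1$ such that, in all settings of order $h+J$,
\[ \E(C_1\widetilde N-N_0)(\gamma\cap P)\ge-C3^Jm_h\ge-C(3/\Lambda)^Jm_{h+J}. \]
Call $w>0$ \emph{attainable} if for every $\eps>0$ there is $k\ge k_0$ such that, for every $j$, some interval $[t,t+w]\subseteq[0,C_1]$ satisfies
\[ \Delta_{j+k}(N_0-t\widetilde N)\le\eps,\qquad\Delta_{j+k}\bigl((t+w)\widetilde N-N_0\bigr)\le\eps . \]
The first display and Lemma~\ref{lem:lln} show that $C_1$ is attainable. We claim that there is an absolute constant $c_1\in(0,1)$ such that $(1-c_1)w$ is attainable whenever $w$ is.

Given $\eps$ and $j$, let $f_1,f_2$ be the two functionals above, and let $h=j+k$. Since $w\widetilde N=f_1+f_2\le f_1^++f_2^+$, the bound \eqref{eq:reference} shows that $\langle f_i^+\rangle_h\ge cwm_h$ for some $i\in\{1,2\}$. This index does not depend on any setting. Take a setting for a cell $P$ of order $h'=h+s+J$, and let $y$ refer to its $(h+s)$-subcells. Write $f_i(\gamma\cap P)$ as a sum over $h$-cells. Apply Lemma~\ref{lem:sum} to the positive parts of the terms, and the deficit bound and \eqref{eq:ybound} to their negative parts. This gives
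\[ \E f_i(\gamma\cap P)\ge cwm_h(y-C3^J)-C\eps m_{h'} . \]
On the other hand, $\E\widetilde N(\gamma\cap P)\le Cm_hy$. So for a small absolute constant $c_1$,
\[ \E(f_i-c_1w\widetilde N)(\gamma\cap P)\ge-C\bigl(\eps+(3/\Lambda)^J\bigr)m_{h'} . \]
Choose $J$ with $(3/\Lambda)^J\le\eps$. By Lemma~\ref{lem:lln}, the deficit of $f_i-c_1w\widetilde N$ is at most $C\eps$ at an order $j+k'$, where $k'$ does not depend on $j$. By \eqref{eq:persist}, the deficit of the other functional at that order is also at most $C\eps$. One end of the interval has thus moved inwards by $c_1w$, which proves the claim.

Hence arbitrarily small $w$ are attainable. Note that $|f_1|\le f_1^-+f_2^-+w\widetilde N$. Using \eqref{eq:persist} again, for each $\eps$ we find $k_1$ and $t_j\in[0,C_1]$ such that
\[ \E\bigl|(N_0-t_j\widetilde N)(\gamma\cap Q)\bigr|\le\eps m_h \]
in all settings of order $h\ge j+k_1$. Apply the Whitney decomposition to $G_n$ with $F=\{\alpha,\beta\}$. By \eqref{eq:scales}, the cells of order at least $j+k_1$ contribute at most $C\eps m_n$ to $\E|(N_0-t_j\widetilde N)([\alpha,\beta])|$, and the others at most $Cm_{j+k_1}$. The latter is at most $\eps m_n$ if $n-j$ is large. Take $a_j=t_jm_j$ and rename $\eps$.
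\end{proof}

For a compact set $S\subseteq[0,1]^2$, let
\[ \Phi_k(S)=2\cdot3^k\sum_{\square}\max_{z\in S}\dist(z,\R^2\setminus\square), \]
where the sum is over the $8^k$ squares of side $3^{-k}$ in the construction of $K$. This function is bounded and continuous in the Hausdorff metric. Put $b_k=\E\Phi_k(\gamma_{(0,0),(1,0)})$.

\begin{theorem}\label{thm:length}
\leavevmode
\begin{enumerate}
\item The limit $\lambda=\lim_{n\to\infty}L_{n+1}/L_n$ exists, and $3<\lambda<8$.
\item For $x,y\in K$, the limit $d_*(x,y)=\lim_{k\to\infty}\Phi_k(\gamma_{xy})/b_k$ exists in $L^1$. Jointly for any finite set of pairs $x,y$,
\[ \bigl(3^{-n}[x_n,y_n],\ L_n^{-1}d_{T_n}(x_n,y_n)\bigr)\to\bigl(\gamma_{xy},d_*(x,y)\bigr)\quad\text{in law.} \]
\end{enumerate}
\end{theorem}

\begin{proof}
We have $N_{n-k}(S)=\Phi_k(3^{-n}(S+(\frac12,\frac12)))$. By Proposition~\ref{prop:shape}, $N_{n-k}([x_n,y_n])$ converges in law to $\Phi_k(\gamma_{xy})$, jointly with the paths and jointly in $k$. In particular $\E N_{n-k}(\gamma_n)\to b_k$. For large $k$, \eqref{eq:cornermean} and the Whitney decomposition show that $b_k>0$ and $\limsup_n\E N_{n-k}([x_n,y_n])\le Cb_k$.

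Let $\eps\in(0,\frac12)$, and take $a_j$ from Proposition~\ref{prop:ratio}. Applying that proposition to $\gamma_n$ gives, for all large $k$,
\begin{equation}\label{eq:norm}
\limsup_{n\to\infty}\,\bigl|a_{n-k}b_k/L_n-1\bigr|\le\eps .
\end{equation}
Use this for $(n,k)$ and for $(n+1,k+1)$, which involve the same number $a_{n-k}$. It follows that the upper and lower limits of $L_{n+1}/L_n$ are both $(1+O(\eps))b_{k+1}/b_k$. So the limit exists. It lies in $[\Lambda,\Lambda']$ by Lemma~\ref{lem:growth}.

Proposition~\ref{prop:ratio} and \eqref{eq:norm} also give, for all large $k$,
\[ \limsup_{n\to\infty}\E\bigl|L_n^{-1}d_{T_n}(x_n,y_n)-b_k^{-1}N_{n-k}([x_n,y_n])\bigr|\le C\eps . \]
Comparing two values of $k$ shows that $\Phi_k(\gamma_{xy})/b_k$ is Cauchy in $L^1$. The same estimate then gives the joint convergence.
\end{proof}

\section{Limit of the tree metric}

Convergence in $L^1$ does not exclude branches of length zero in the limit, so we treat this point first.

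\begin{lemma}\label{lem:positive}
For $\eps>0$ there is $\xi>0$ such that, for large $n$, with probability at least $1-\eps$ every path in $T_n$ of diameter at least $\eps3^n$ has at least $\xi m_n$ edges.
\end{lemma}

\begin{proof}
Let $P$ be an $(h+J)$-cell of $G_n$, and let $\gamma=[\alpha,\beta]$ with $\alpha,\beta\notin P^3$. We claim that the event
\[ \mathsf B=\{\gamma\cap P\ne\varnothing,\ |\gamma\cap P^2|\le m_h\} \]
has arbitrarily small probability, uniformly in $P,\alpha,\beta$, if $J$ and $h$ are large.

Give each $h$-cell the weight $\kappa_Q=\exp(-3^{-h}\dist(Q,P^1))$, and put $W(S)=3^J+\sum_{Q\cap S\ne\varnothing}\kappa_Q$. The sums below run over the ordinary $h$-cells in $P^2$; all other cells have total weight at most $C$. Nearby cells have comparable weights. If $\gamma$ meets $P$, it meets at least $3^J$ cells of weight $1$. So for large $J$, using \eqref{eq:cross},
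\[ \sum\kappa_Q\one_{\sV_Q}\le CW(\gamma)\quad\text{always},\qquad\sum\kappa_Q\one_{\sC_Q}\ge cW(\gamma)\quad\text{on }\mathsf B . \]
Let $(2q+1)^2\le3^J$, and define the $\cF_Q$-measurable variables
\[ U_Q=\one\{|(\Gamma_Q\cap P^2)\setminus Q^q|\le m_h\}\big/W(\Gamma_Q)\le1/W(\gamma). \]
If $\mathsf B$ occurs and $\Gamma_Q\subseteq\gamma\cup Q^q$, then $U_Q\ge1/(2W(\gamma))$. By Lemma~\ref{lem:stable},
\[ \Prob(\mathsf B)\le C\eps_q+C\,\E\sum\kappa_Q\one_{\sC_Q}U_Q . \]
Let $g(S)=\min(1,|S|/m_h)$. For any small $p$ and large $h$, \eqref{eq:reference} and the second moment bound of Lemma~\ref{lem:moments} give $\langle g\rangle_{h-s}\ge c_p$. Since $g$ is monotone, Proposition~\ref{prop:insert} yields
\[ \Prob(\sC_Q\mid\cF_Q)\le p\one_{\sV_Q}+C_p\,\E(g(\gamma\cap Q)\mid\cF_Q). \]
Hence
\[ \Prob(\mathsf B)\le C\eps_q+Cp+C_p\,\E\sum g(\gamma\cap Q)U_Q . \]
If some $U_Q$ is non-zero, then $\gamma\cap P^2$ has at most $m_h$ vertices outside $Q^q$, so $\sum_{Q'}g(\gamma\cap Q')\le(2q+1)^2+1$. The last term above is therefore at most $C_pq^23^{-J}$. Choosing first $p$ and $q$, and then $J$, proves the claim.

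A tree path of diameter at least $\eps3^n$ has a subpath $\pi\subseteq\Tr(\eps3^n/7)$ containing a vertex $z$ at distance at least $\eps3^n/6$ from both ends of $\pi$. By Lemma~\ref{lem:coarse} there are $l$ and $\delta$ such that, with high probability, every such $\pi$ extends to a path $\gamma$ between two points of $3^nV_l$ with no $(\eps/7,\delta)$-quasi-loop. Choose $k$ with $4\cdot3^{-k}\le\delta$, and let $P$ be the $(n-k)$-cell of $z$. Then $\gamma\cap P^2\subseteq\pi$, and the ends of $\gamma$ are outside $P^3$. The number of choices for $P$ and these ends does not depend on $n$. By the claim, for large $J$, with high probability every such $\pi$ has more than $m_{n-k-J}\ge8^{-k-J}m_n$ vertices.
\end{proof}

\begin{lemma}\label{lem:uniform}
Fix $a\in(0,1)$. For $1\le k\le n$ and $h=n-k$, the following hold with probability at least $1-C3^{-k}$.
\begin{enumerate}
\item If $d_{T_n}(u,v)<cm_h$, then $|u-v|\le(k+3)3^h$.
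\item Every path in $T_n$ has at most $C3^{ak}m_h$ vertices in each $h$-cell.
\item In its graph metric, $T_n$ is covered by $C8^k$ balls of radius $Ck^23^{ak}m_h$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call an ordinary $h$-cell $Q$ \emph{short} if $Q^1$ contains a tree path of diameter at least $3^h$ with fewer than $\xi m_h$ edges. Given $\eps$, we can choose $\xi$ so that $\Prob(Q\text{ is short}\mid\cF_Q)\le\eps$ for all $h$. For large $h$ this follows from Lemma~\ref{lem:positive} in $G_{h+s}$ and Proposition~\ref{prop:compare}. For the remaining $h$ we make $\xi m_h<1$. If (1) fails with $c=\xi$, then all ordinary cells met by $[u,v]$ are short. So there is a chain of $k$ distinct adjacent cells, all but $C$ of which are short. Use the classes modulo $25$ from the proof of Lemma~\ref{lem:moments}. The probability of such a chain is at most $8^k4^k\eps^{k/625-C}$, which is $O(3^{-k})$ for small $\eps$.

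By Lemma~\ref{lem:moments} with a large exponent, except with probability $C3^{-k}$ we have $Z^0_Q\le3^{a(n-i)}m_i$ for all ordinary cells $Q$ of all orders $i\le h$. Let $Q$ be any $h$-cell, and let $F$ have boundedly many points in $Q^*$. In a subcell that is admissible for $F$, the tree $T_n(F)$ is covered by strands. The Whitney decomposition and \eqref{eq:scales} give
\[ |T_n(F)\cap Q|\le C\sum_{i\le h}3^{a(n-i)}m_i\le C3^{ak}m_h . \]
For $|F|=2$ this is (2). For $F=3^nV_k$ it shows that $T_n(F)$ has at most $C8^k3^{ak}m_h$ vertices. Being connected, $T_n(F)$ is covered by $C8^k$ balls of radius $C3^{ak}m_h$. By Lemma~\ref{lem:attach} with $M=Ck$, except with probability $C3^{-k}$ the path from any vertex to $T_n(F)$ meets at most $Ck^2$ cells of order $h$. Now (2) gives (3).
\end{proof}

We consider compact metric spaces equipped with a probability measure, a continuous map to $K$, and finitely many distinguished points. To compare two of them, embed them isometrically in a common space. Add the Hausdorff distance between the graphs of the two maps, the Prokhorov distance between the measures, and the distances between corresponding points. The infimum over embeddings defines the \emph{spatial Gromov--Hausdorff--Prokhorov topology}; compare \cite{BCK17,Croydon18}. Let $\mu_n$ be the uniform probability measure on $VG_n$, and let $\phi_n(v)=3^{-n}v$.

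\begin{theorem}\label{thm:tree}
For every finite $F\subset K$, the spaces
\[ \bigl(VG_n,\ L_n^{-1}d_{T_n},\ \mu_n,\ \phi_n,\ (x_n)_{x\in F}\bigr) \]
converge in law in the spatial Gromov--Hausdorff--Prokhorov topology. The limit $(\cT,d,\mu,\phi)$ almost surely has the following properties.
\begin{enumerate}
\item $(\cT,d)$ is a compact $\R$-tree, and $\mu$ has full support.
\item $\phi$ maps $\cT$ onto $K$ and is H\"older continuous with every exponent below $\log3/\log\lambda$.
\item $\dim_H(\cT,d)=\log8/\log\lambda$.
\end{enumerate}
\end{theorem}

\begin{proof}
Write $d_n=L_n^{-1}d_{T_n}$. By \eqref{eq:scales}, $c8^{-k}\le m_{n-k}/L_n\le C3^{-k}$. So Lemma~\ref{lem:uniform} gives tightness of the diameters and covering numbers, and equicontinuity in probability of the maps $\phi_n$. By the theorems of Gromov and Arzel\`a--Ascoli, the laws are tight.

To identify the limit, consider the finite subspace $3^nV_k\cup F_n$, with the uniform measure on $3^nV_k$. For fixed $k$ it converges in law, by Theorem~\ref{thm:length}. We show that it approximates the whole space in probability as $k\to\infty$, uniformly in large $n$; this implies that all subsequential limits agree.

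By Lemma~\ref{lem:uniform}(2), with high probability all tree paths of small rescaled diameter have small $d_n$-length. Lemma~\ref{lem:coarse}(2) therefore shows that $3^nV_k$ is $\eps$-dense for $d_n$ with high probability when $k$ is large. Next let $\hat v$ be the mark of the $(n-k)$-cell of a vertex $v$. By Wilson's algorithm and Lemma~\ref{lem:walk}(2), the path $[v,\hat v]$ is likely to have small diameter. Hence
\begin{equation}\label{eq:near}
\lim_{k\to\infty}\limsup_{n\to\infty}\max_v\Prob(d_n(v,\hat v)>\eps)=0 .
\end{equation}
The map $v\mapsto\hat v$ sends $\mu_n$ to the uniform measure on $3^nV_k$, so the Prokhorov distance is small in probability. Equicontinuity controls the maps. This proves convergence.

The limit is an $\R$-tree, being a limit of trees whose edge lengths tend to zero. Let $x\in V_l$. By \eqref{eq:near}, for large $k$, with high probability at least half of the $(n-k)$-cell with mark $x_n$ lies within $d_n$-distance $\eps$ of $x_n$. Together with the density of $3^nV_l$, this bounds the measures of all $2\eps$-balls from below, in probability. So $\mu$ has full support. The map $\phi$ is onto because $\phi_n(VG_n)=V_n\to K$.

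By Theorem~\ref{thm:length} and \eqref{eq:scales}, the limit points of $m_{n-k}/L_n$ as $n\to\infty$ are comparable to $\lambda^{-k}$. Pass to the limit in Lemma~\ref{lem:uniform} and apply the Borel--Cantelli lemma. For each $a\in(0,1)$, almost surely the following hold for all large $k$:
\begin{itemize}
\item[(i)] $d(u,v)<c\lambda^{-k}$ implies $|\phi(u)-\phi(v)|\le(k+3)3^{-k}$;
\item[(ii)] the part of any arc of $\cT$ that is mapped into a given open ball of radius $3^{-k}$ has length at most $C3^{ak}\lambda^{-k}$, uniformly over arcs and balls;
\item[(iii)] $\cT$ is covered by $C8^k$ balls of radius $Ck^23^{ak}\lambda^{-k}$.
\end{itemize}
Statement (i) gives the H\"older continuity. Since $\dim_HK=\log8/\log3$, this implies the lower bound in (3). The upper bound follows from (iii) as $a\to0$.
\end{proof}

For distinct $x,y\in K$, let $X_n(t)$ be $3^{-n}$ times the position after $L_nt$ steps of loop-erased random walk from $x_n$ to $y_n$ on $G_n$. We interpolate linearly and keep the curve constant after it reaches its endpoint.

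\begin{theorem}\label{thm:walk}
The curves $X_n$ converge in law, uniformly on $[0,\infty)$, to a curve $X$ from $x$ to $y$ of duration $d_*(x,y)\in(0,\infty)$. Almost surely, $X$ is injective on $[0,d_*(x,y)]$, it is H\"older continuous with every exponent below $\log3/\log\lambda$, and
\[ \dim_HX([0,\infty))=\frac{\log\lambda}{\log3}\in\Bigl(1,\frac{\log8}{\log3}\Bigr). \]
\end{theorem}

\begin{proof}
Realize the walk as $[x_n,y_n]$, and apply Theorem~\ref{thm:tree} with $F=\{x,y\}$. By Skorokhod's theorem we may assume almost sure convergence. Every subsequential limit of the discrete geodesics is a geodesic of $\cT$ between the two distinguished points, and this geodesic is unique. So $X_n$ converges uniformly to its image $X$ under $\phi$. Its duration is positive because $x\ne y$.

H\"older continuity, and with it the upper bound on the dimension, follows from Theorem~\ref{thm:tree}(2). The lower bound follows from (ii) above and the mass distribution principle, applied to the occupation measure of $X$. Finally, by Lemma~\ref{lem:coarse}(1), almost surely $X(t)=X(t')$ with $t<t'$ implies that $X$ is constant on $[t,t']$. By (ii), this is impossible for $t'\le d_*(x,y)$.
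\end{proof}

\begin{corollary}\label{cor:rw}
Let $Y^n$ be the continuous-time random walk on $T_n$ that starts at the origin and crosses each edge at rate $1$. The annealed laws of $(3^{-n}Y^n_{8^nL_nt})_{t\ge0}$ converge in the Skorokhod topology to the annealed law of the image under $\phi$ of Brownian motion on $(\cT,d,\mu)$.
\end{corollary}

\begin{proof}
On a tree, effective resistance equals graph distance. So the time-changed walk is the process associated with the resistance metric $L_n^{-1}d_{T_n}$ and the measure $\mu_n$. We use the compact case of \cite[Theorem~7.2]{Croydon18}: if random rooted compact resistance metric spaces, with measures of full support, converge in law in the spatial Gromov--Hausdorff--Prokhorov topology to a space of the same kind, then the annealed laws of the embedded processes converge. Theorem~\ref{thm:tree} supplies the hypothesis.
\end{proof}

\section{Other self-similar graphs}

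The proof uses the resistance bound \eqref{eq:resinf} with $\theta>0$, the convergence of resistance ratios, and the finiteness of the set of patterns. It also uses some geometry specific to the standard carpet: the corridors built from Lemma~\ref{lem:geometry}, the strand \eqref{eq:turn}, and the fact that only $O(3^J)$ subcells of depth $J$ lie along the border of a cell. No planar duality or counting formula is involved. We therefore expect the method to extend to other generalized carpets whose Brownian motion hits points, although we have not carried this out. When points are polar, Lemma~\ref{lem:walk} fails, and the sweeps of Proposition~\ref{prop:insert} no longer have bounded cost.

On the gasket the expected length is an explicit sum of two exponentials \cite{STW}. For the carpet, it remains open whether $L_n\sim c\lambda^n$. A proof along the present lines would need rates of convergence in Propositions~\ref{prop:res}, \ref{prop:shape} and \ref{prop:ratio}.

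\begin{thebibliography}{99}

\bibitem{AB} M. Aizenman and A. Burchard, \emph{H\"older regularity and dimension bounds for random curves}, Duke Math. J. \textbf{99} (1999).

\bibitem{ABNW} M. Aizenman, A. Burchard, C. M. Newman and D. B. Wilson, \emph{Scaling limits for minimal and random spanning trees in two dimensions}, Random Structures Algorithms \textbf{15} (1999).

\bibitem{Aldous} D. Aldous, \emph{The random walk construction of uniform spanning trees and uniform labelled trees}, SIAM J. Discrete Math. \textbf{3} (1990).

\bibitem{ACHS} O. Angel, D. A. Croydon, S. Hernandez-Torres and D. Shiraishi, \emph{Scaling limits of the three-dimensional uniform spanning tree and associated random walk}, Ann. Probab. \textbf{49} (2021).

\bibitem{BB89} M. T. Barlow and R. F. Bass, \emph{The construction of Brownian motion on the Sierpinski carpet}, Ann. Inst. H. Poincar\'e Probab. Statist. \textbf{25} (1989).

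\bibitem{BB99} M. T. Barlow and R. F. Bass, \emph{Random walks on graphical Sierpinski carpets}, in: Random Walks and Discrete Potential Theory, Cambridge Univ. Press, 1999.

\bibitem{BBKT} M. T. Barlow, R. F. Bass, T. Kumagai and A. Teplyaev, \emph{Uniqueness of Brownian motion on Sierpi\'nski carpets}, J. Eur. Math. Soc. \textbf{12} (2010).

\bibitem{BCK05} M. T. Barlow, T. Coulhon and T. Kumagai, \emph{Characterization of sub-Gaussian heat kernel estimates on strongly recurrent graphs}, Comm. Pure Appl. Math. \textbf{58} (2005).

\bibitem{BCK17} M. T. Barlow, D. A. Croydon and T. Kumagai, \emph{Subsequential scaling limits of simple random walk on the two-dimensional uniform spanning tree}, Ann. Probab. \textbf{45} (2017).

\bibitem{Broder} A. Broder, \emph{Generating random spanning trees}, Proc. 30th IEEE Symposium on Foundations of Computer Science, 1989.

\bibitem{CLS} G. Cai, X. Li and D. Shiraishi, \emph{Characterization and scaling limit of three-dimensional loop-erased random walk and random-walk loop-catchers}, arXiv:2610.12047.

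\bibitem{Cao} S. Cao, \emph{Scaling limits of loop-erased Markov chains on resistance spaces via a partial loop-erasing procedure}, arXiv:2201.08899.

\bibitem{CaoChen} S. Cao and Z.-Q. Chen, \emph{Convergence of resistances on generalized Sierpi\'nski carpets}, arXiv:2402.01949.

\bibitem{Croydon15} D. A. Croydon, \emph{Moduli of continuity of local times of random walks on graphs in terms of the resistance metric}, Trans. London Math. Soc. \textbf{2} (2015).

\bibitem{Croydon18} D. A. Croydon, \emph{Scaling limits of stochastic processes associated with resistance forms}, Ann. Inst. H. Poincar\'e Probab. Statist. \textbf{54} (2018).

\bibitem{GPS} C. Garban, G. Pete and O. Schramm, \emph{Pivotal, cluster, and interface measures for critical planar percolation}, J. Amer. Math. Soc. \textbf{26} (2013).

\bibitem{GM} E. Gwynne and J. Miller, \emph{Existence and uniqueness of the Liouville quantum gravity metric for $\gamma\in(0,2)$}, Invent. Math. \textbf{223} (2021).

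\bibitem{HM} K. Hattori and M. Mizuno, \emph{Loop-erased random walk on the Sierpinski gasket}, Stochastic Process. Appl. \textbf{124} (2014).

\bibitem{HS} N. Holden and X. Sun, \emph{SLE as a mating of trees in Euclidean geometry}, Comm. Math. Phys. \textbf{364} (2018).

\bibitem{Kenyon} R. Kenyon, \emph{The asymptotic determinant of the discrete Laplacian}, Acta Math. \textbf{185} (2000).

\bibitem{Kesten} H. Kesten, \emph{On the number of self-avoiding walks}, J. Math. Phys. \textbf{4} (1963).

\bibitem{Kozma} G. Kozma, \emph{The scaling limit of loop-erased random walk in three dimensions}, Acta Math. \textbf{199} (2007).

\bibitem{KZ} S. Kusuoka and X. Y. Zhou, \emph{Dirichlet forms on fractals: Poincar\'e constant and resistance}, Probab. Theory Related Fields \textbf{93} (1992).

\bibitem{LL} G. F. Lawler and V. Limic, \emph{Random Walk: A Modern Introduction}, Cambridge Univ. Press, 2010.

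\bibitem{LSW} G. F. Lawler, O. Schramm and W. Werner, \emph{Conformal invariance of planar loop-erased random walks and uniform spanning trees}, Ann. Probab. \textbf{32} (2004).

\bibitem{LV} G. F. Lawler and F. Viklund, \emph{Convergence of loop-erased random walk in the natural parameterization}, Duke Math. J. \textbf{170} (2021).

\bibitem{LS} X. Li and D. Shiraishi, \emph{Convergence of three-dimensional loop-erased random walk in the natural parametrization}, arXiv:1811.11685.

\bibitem{Schramm} O. Schramm, \emph{Scaling limits of loop-erased random walks and uniform spanning trees}, Israel J. Math. \textbf{118} (2000).

\bibitem{STW} M. Shinoda, E. Teufl and S. Wagner, \emph{Uniform spanning trees on Sierpi\'nski graphs}, ALEA Lat. Am. J. Probab. Math. Stat. \textbf{11} (2014); arXiv:1305.5114.

\bibitem{Shiraishi} D. Shiraishi, \emph{Growth exponent for loop-erased random walk in three dimensions}, Ann. Probab. \textbf{46} (2018).

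\bibitem{Wilson} D. B. Wilson, \emph{Generating random spanning trees more quickly than the cover time}, Proc. 28th ACM Symposium on Theory of Computing, 1996.

\end{thebibliography}

\end{document}
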